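\documentclass[12pt,oneside]{amsart}
\usepackage{amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PSH}{{\rm PSH}}
\newcommand{\capa}{{\rm Cap}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Monge-Amp\`ere potentials and lemniscates]{Monge-Amp\`ere potentials and Hilbert's lemniscate theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X,L)$ be a polarized manifold of dimension $n$. We show that, away from the support of its Monge-Amp\`ere measure, every continuous potential is a locally uniform limit of potentials defined by only $n$ sections. We deduce Hilbert's lemniscate theorem for arbitrary polynomially convex compact sets in $\CC^n$. We also prove that real analytic solutions of the homogeneous complex Monge-Amp\`ere equation on a Stein manifold are dense among continuous solutions.
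\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Monge-Amp\`ere capacities are computed by extremal functions, which solve the homogeneous Monge-Amp\`ere equation away from their contact sets \cite{BT82,GZ05}. Estimates for these functions underlie C.H. Lu's theorem that the Monge-Amp\`ere capacities of a compact K\"ahler manifold are comparable \cite{Lu}. The simplest solutions of the homogeneous equation in dimension $n$ are the functions
\[
\frac1m\log|F|,\qquad F=(F_1,\dots,F_n)\ \text{holomorphic},
\]
away from the zeros of $F$. They are real analytic, they are harmonic along the fibres of a map to $\PP^{n-1}$, and their mass is found by counting zeros. In this note we prove that every continuous solution, on a Stein manifold or in an ample class, can be approximated by these.

Throughout, $n\geq 2$. Let $X$ be a compact connected complex manifold of dimension $n$, and let $L$ be a Hermitian line bundle whose curvature $\omega$ is a K\"ahler form. For $s=(s_1,\dots,s_n)\in H^0(X,L^m)^n$ we put $|s|^2=\sum|s_i|^2$. Our main result is the following.

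\begin{theorem}\label{thm: main}
Let $u\in\PSH(X,\omega)$ be continuous and let $S$ be the support of $(\omega+dd^cu)^n$. There exist integers $m_j\to+\infty$ and $s^j\in H^0(X,L^{m_j})^n$ such that the functions $u_j:=m_j^{-1}\log|s^j|$ satisfy:
\begin{enumerate}
\item $u_j\leq u+1/j$ on $X$;
\item $u_j\to u$ uniformly on compact subsets of $X\setminus S$;
\item the zeros of $s^j$ are simple, and $m_j^{-n}\sum_{s^j(x)=0}\delta_x\to(\omega+dd^cu)^n$ weakly.
\end{enumerate}
In particular, any neighborhood of $S$ contains all the zeros of $s^j$ for $j$ large.
\end{theorem}

For instance, let $u$ be the relative extremal function of a finite union $E$ of closed balls. Then all the zeros gather near $E$ and near $\{u=0\}$, and $\capa_\omega(E)$ is the limit of the number of zeros near $E$ divided by $m_j^n$.

Uniform approximation by an unrestricted number of sections is classical. The difficulty with $n$ sections is that they have about $m^n$ common zeros, and a single misplaced zero destroys (2).

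Hilbert's lemniscate theorem \cite{Hil} states that a polynomially convex compact set in $\CC$ is approximated by sets $\{|P|\leq1\}$, with $P$ a polynomial. Theorem \ref{thm: main} extends it to all dimensions. A polynomial map $\CC^n\to\CC^n$ of degree $m$ is called regular if its homogeneous part of degree $m$ vanishes only at the origin, that is, if it extends to an endomorphism of $\PP^n$.

\begin{theorem}\label{thm: Hilbert}
Let $K\subset\CC^n$ be a non-empty polynomially convex compact set and let $U$ be a neighborhood of $K$. There is a regular polynomial map $F=(F_1,\dots,F_n)$ such that
\[
K\subset\{z\in\CC^n : |F_1(z)|<1,\dots,|F_n(z)|<1\}\Subset U.
\]
There is also a regular polynomial map of degree at least $2$ whose filled Julia set contains $K$ and is contained in $U$.
\end{theorem}

E. Bishop \cite{Bis} obtained such an approximation by a union of \emph{some} of the connected components of a polyhedron defined by $n$ functions. This construction is used in the work of S. Nivoche \cite{Niv04} and E. Poletsky \cite{Pol} on Zahariuta's conjecture. T. Bloom, N. Levenberg and Yu. Lyubarskii \cite{BLL} proved the lemniscate theorem for circled sets in $\CC^2$. Nivoche \cite{Niv09} treated balanced sets in $\CC^n$, and for general $K$ she produced proper polynomial maps with \emph{almost all} of their zeros near $K$. To our knowledge Theorem \ref{thm: Hilbert} was not known for general $K$ in any dimension $n\geq2$. For Julia sets in one variable see \cite{LY}.

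The same method gives a density theorem for the homogeneous equation.

\begin{theorem}\label{thm: Stein}
Let $u$ be a continuous plurisubharmonic function on a Stein manifold $Y$ of dimension $n$. Then $(dd^cu)^n=0$ if and only if, for every compact $K\subset Y$ and every $\eps>0$, there are $m\geq1$ and a holomorphic map $F:Y\to\CC^n$ such that
\[
\Big|\frac1m\log|F|-u\Big|<\eps\quad\text{on } K .
\]
In particular, a continuous solution is a uniform limit on $K$ of solutions which are real analytic near $K$.
\end{theorem}

A. Sadullaev \cite{Sad} characterized maximal plurisubharmonic functions as limits of functions whose Monge-Amp\`ere measures tend to zero. In Theorem \ref{thm: Stein} these measures vanish identically near $K$. The approximants are harmonic along holomorphic curves, although by R. Dujardin's examples \cite{Duj} the limit need not have any such structure, even when it is $C^{1,\alpha}$. We refer to \cite[Section 1.1]{DGZ} for this circle of questions, and to \cite{DH} for recent work on maximal functions with analytic singularities. We give no bound on the degrees $m$, and in the compact case we do not treat transcendental classes.

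We now describe the proof of Theorem \ref{thm: main}. We approximate $\omega+dd^cu$ by a K\"ahler form $\alpha$ such that $\tr_\alpha\omega$ is very large away from $S$. The first $n-1$ sections cut out a curve $Z$ of the kind constructed by S. Donaldson \cite{Don96}, whose geometry with respect to $\alpha$ is controlled by constants \emph{depending only on $n$}. After local averaging, $\omega|_Z$ then dominates a large multiple of $\alpha|_Z$. The maximum principle on $Z$ lets us sweep $\alpha|_Z$ into a neighborhood of $S$ with a uniformly small change of potential. We extend the resulting flat metric to a tube around $Z$. The last section is built from an almost flat frame on this tube, so it has no zero there.

\subsection*{Organization of the note}
Section \ref{sect: prelim} collects the tools we need. The sections are constructed in Section \ref{sect: construction}. The three theorems above are proved in Section \ref{sect: applications}, which ends with an application to the Donaldson-Semmes equation.

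\section{Preliminaries}\label{sect: prelim}

\subsection{Quasi plurisubharmonic functions and sections}
We use $dd^c=\frac i\pi\partial\bar\partial$ and write $\omega_u=\omega+dd^cu$. The curvature of a Hermitian line bundle is $-dd^c\log|e|$, where $e$ is a local holomorphic frame. Thus $v=m^{-1}\log|s|$ is $\omega$-psh for every non-zero tuple $s$ of sections of $L^m$. If $s$ has $n$ components and simple zeros, then
\begin{equation}\label{eq: zeros}
\omega_v^n=m^{-n}\sum_{s(x)=0}\delta_x ,
\end{equation}
where the left-hand side is Demailly's operator for isolated singularities \cite[Chapter III]{Dem}.

On a compact K\"ahler manifold, every $\omega$-psh function is a decreasing limit of smooth strictly $\omega$-psh functions \cite{BK}. We also use the domination principle \cite[Corollary 2.5]{BEGZ}: if $u,v\in\PSH(X,\omega)$, $u$ is bounded, and $v\leq u$ almost everywhere with respect to $\omega_u^n$, then $v\leq u$ on $X$.

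\subsection{Extremal functions}
The following lemma is well known.

\begin{lemma}\label{lem: envelope}
Let $(X,\omega)$ be compact K\"ahler, let $E\neq\emptyset$ be a finite union of closed coordinate balls, and let $f\in C^0(E)$. Then
\[
P_E(f):=\sup\{v\in\PSH(X,\omega): v\leq f\text{ on }E\}
\]
is continuous and $\omega$-psh, and its Monge-Amp\`ere measure is supported on $E$.
\end{lemma}

\begin{proof}
The regularization $v=P_E(f)^*$ is bounded and $\omega$-psh, and $\omega_v^n=0$ outside $E$ by balayage \cite{BT82,GZ05}. We have $v\leq f$ almost everywhere on $E$, hence in the interior of $E$. A ball is not thin at its boundary points, so $v\leq f$ on $E$. Let $v_j\searrow v$ be smooth $\omega$-psh functions. By Dini's lemma $v_j\leq f+o(1)$ on $E$. Hence $v_j-o(1)\leq P_E(f)\leq v_j$ on $X$.
\end{proof}

\subsection{The $L^2$ estimate and the local lemma}
We use H\"ormander's estimate in the following form \cite{Dem82}. Here ${\rm Ric}(\alpha)$ is the curvature of the anticanonical bundle.

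\begin{theorem}\label{thm: L2}
Let $(X,\alpha)$ be a K\"ahler manifold which is compact or Stein. Let $F$ be a line bundle with a continuous Hermitian metric whose curvature current $\Theta$ satisfies $\Theta+{\rm Ric}(\alpha)\geq\alpha$. For every $\bar\partial$-closed $F$-valued $(0,1)$-form $\gamma\in L^2$ there is $v$ with $\bar\partial v=\gamma$ and $\|v\|_{L^2}\leq\|\gamma\|_{L^2}$.
\end{theorem}

We also need the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}.

\begin{theorem}\label{thm: LLL}
Consider finitely many events, each of probability at most $p$. Assume that each event is independent of the family formed by all but at most $d$ of the others. If $ep(d+1)\leq1$, then with positive probability none of the events occurs.
\end{theorem}

\section{Construction of the sections}\label{sect: construction}

In this section $X$ is connected of dimension $n$, and is either compact or Stein. Let $L$ be a Hermitian line bundle on $X$ whose curvature $\alpha$ is K\"ahler. We fix a compact set $K$ in an open set $\Omega\Subset X$, numbers $M\geq1$ and $\eps\in(0,1)$, and a smooth function $w$. We assume that on $\Omega$
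\begin{equation}\label{eq: hyp}
0\leq w\leq M,\qquad \beta:=\alpha+dd^cw\geq0,\qquad \tr_\alpha\beta\geq A:=C_nM/\eps .
\end{equation}
The constant $C_n\geq1$ depends only on $n$ and is chosen in Proposition \ref{prop: sweep}.

If $X$ is compact we put $X'=K'=X$. Otherwise we put $K'=\overline\Omega$ and let $X'\Subset X$ be a Stein neighborhood of $K'$. Choose open sets $K\subset\Omega_0\Subset\Omega_1\Subset\Omega$. Multiplying a cut-off function by a small constant $a\in(0,\eps)$, we obtain an $\alpha$-psh function
\[
b\in C_c^\infty(\Omega_0),\qquad b=a\ \text{ near }K .
\]

Let $N$ be a large integer. \emph{Positive constants denoted by $C,c$ depend only on $n$.} Constants denoted by $C'$ may depend on all the data above, but not on $N$. Every assertion is made for $N$ larger than a threshold depending on all the data. Unless stated otherwise, $o(1)$ refers to $N\to+\infty$ and is uniform in the points considered.

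\subsection{A curve with controlled geometry}
At each $p\in\overline\Omega_1$ choose centered holomorphic coordinates $z^p$ and a frame $e_p$ of $L$ such that
\[
\log|e_p|=-|z^p|^2+O(|z^p|^3),
\]
on balls of a fixed radius and with bounds uniform in $p$. By \eqref{eq: hyp}, after a unitary change of coordinates,
\begin{equation}\label{eq: direction}
\beta\geq \frac An\, dd^c|z^p_n|^2\quad\text{at }p .
\end{equation}
Let $d$ be the distance of $\alpha$, normalized to agree infinitesimally with $|z^p|$ at $p$. Fix $r_0>0$ so small that, on $\{|z^p|<2r_0\}$, the ratio of $d$ to the Euclidean distance lies in $[0.9,1.1]$ and $\log|e_p|\leq-|z^p|^2/2$. Let $\chi_p$ be a cut-off function supported in $\{|z^p|<r_0\}$ and equal to $1$ on $\{|z^p|<r_0/2\}$.

From now on distances on $X$ are measured with $d_N=\sqrt N d$. Near $p$ we use the coordinates $z=\sqrt Nz^p$ and the balls $B_p(R)=\{|z|<R\}$. Let $\Lambda$ be a maximal $1$-separated subset of $\overline\Omega_1$. The balls $B_p(3/2)$, $p\in\Lambda$, cover $\overline\Omega_1$.

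To a holomorphic map $f=(f_1,\dots,f_{n-1})$ of the variable $z$ we associate the vector field $V$ defined by
\[
Vg=\det\frac{\partial(f_1,\dots,f_{n-1},g)}{\partial(z_1,\dots,z_n)} .
\]
It is tangent to the fibres of $f$. Up to sign, its coefficients are the maximal minors of $df$.

The next lemma is an instance of the estimated transversality of Donaldson \cite{Don96} and D. Auroux \cite{Aur}. Since the dependence of the constants is essential here, we give a proof. It uses the local lemma in place of their iteration.

\begin{lemma}\label{lem: Donaldson}
There is $s'\in H^0(X',L^N)^{n-1}$, with $|s'|\leq C'$ on $K'$, such that for every $p\in\Lambda$ the map $f=s'/e_p^N$ satisfies
\begin{equation}\label{eq: transverse}
|f|\leq C,\qquad |f|+|Vz_n|+|V^2z_n|\geq c\qquad\text{on }B_p(3).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the space of polynomial maps $\CC^n\to\CC^{n-1}$ of degree at most $2$. We write $jf(x)\in\mathcal P$ for the second order Taylor polynomial of $f(x+\cdot)$. Let $\Sigma\subset\mathcal P$ be the algebraic set on which $f$, $Vz_n$ and $V^2z_n$ vanish at $0$.

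The set $\Sigma$ has codimension $n+1$. Indeed, $f(0)=0$ gives $n-1$ linear conditions. The function $Vz_n(0)$ is the determinant of a generic matrix, so it is an irreducible polynomial in the remaining coefficients. Finally, $f=(z_1^2-z_n,z_2,\dots,z_{n-1})$ has $f(0)=0$, $Vz_n(0)=0$ and $V^2z_n(0)\neq0$.

Choose $P_q$, $q\in\Lambda$, independently and uniformly in the unit ball of $\mathcal P$, and put
\[
\tilde s=\sum_{q\in\Lambda}\chi_q\,P_q(\sqrt Nz^q)\,e_q^N .
\]
The term of index $q$ has norm at most $Ce^{-d_N(\cdot,q)^2/4}$. At a given point, at most $C(1+R)^{2n}$ non-zero terms have their center within distance $R$. Hence $|\tilde s|\leq C$.

Fix a small $\eta>0$ and let $R=2\log(1/\eta)$. On $B_p(4)$, write the sum of the terms with $d_N(p,q)\leq R$ as $f_p^R e_p^N$. Then $f_p^R$ is holomorphic and $|f_p^R|\leq C$. The remaining terms contribute at most $Ce^{-R}=C\eta^2$.

Let $\mathcal B_p$ be the event that $\dist(jf_p^R(x),\Sigma)<2\eta$ for some $x\in B_p(3)$. On $B_p(3)$ the map $jf^R_p$ is bounded by $C$ and is $C$-Lipschitz. So $\mathcal B_p$ implies that $\dist(jf_p^R(x),\Sigma)<C\eta$ at one of the $C\eta^{-2n}$ points $x$ of a fixed $\eta$-net. Fix such an $x$ and all $P_q$ with $q\neq p$. The map $P_p\mapsto jf_p^R(x)$ is then affine and volume preserving. In a ball of radius $C$, the $C\eta$-neighborhood of $\Sigma$ has volume at most $C\eta^{2n+2}$. Therefore $\mathcal B_p$ has probability at most $C\eta^2$.

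The event $\mathcal B_p$ is independent of the family of all $\mathcal B_q$ with $d_N(p,q)>2R$, and there are at most $CR^{2n}$ other indices. Since $\eta^2R^{2n}\to0$ as $\eta\to0$, Theorem \ref{thm: LLL} applies for all $\eta$ below a constant depending only on $n$. We choose the $P_q$ so that no $\mathcal B_p$ occurs.

The form $\bar\partial\tilde s$ is exponentially small in $N$. By Theorem \ref{thm: L2} there is a holomorphic $s'$ on $X'$ such that $\|s'-\tilde s\|_{L^2}$ is exponentially small. The mean value inequality on balls of $d_N$-radius $1$ gives the upper bounds. By Cauchy's estimates,
\[
|jf-jf_p^R|\leq C\eta^2+o(1)\leq\eta\quad\text{on }B_p(3),
\]
if $\eta=\eta(n)$ is small enough. Thus $jf$ takes its values in a compact subset of $\mathcal P\setminus\Sigma$ which depends only on $n$. This proves \eqref{eq: transverse}.
\end{proof}

We fix such an $s'$ and put
\[
Z=\{s'=0\},\qquad \sigma=N^{-1}\log|s'| .
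\]
The function $\sigma$ is $\alpha$-psh, and $\sigma\leq o(1)$ on $K'$.

At a point of $B_p(2)$ where $|f|$ is small, \eqref{eq: transverse} forces one of the maximal minors of $df$ to have modulus at least $c$. So $(z_k,f)$ has Jacobian of modulus at least $c$ for some $k$. The inverse function theorem, with the bound $|f|\leq C$, gives the following two facts.
\begin{itemize}
\item If $y\in\overline\Omega_1$ and $|s'(y)|\leq c$, then $d_N(y,Z)\leq C|s'(y)|$.
\item Each $x\in Z\cap\overline\Omega_1$ has a neighborhood $Q_x\subset B_p(2)$, for some $p\in\Lambda$, and a chart centered at $x$,
\[
(\zeta,f):Q_x\longrightarrow\{|\zeta|<1\}\times\{|f|<c\},
\]
which is biholomorphic and $C$-bi-Lipschitz.
\end{itemize}
We write $\Delta_x(t)=Z\cap Q_x\cap\{|\zeta|<t\}$. If $t\leq3/4$ and $t'\leq c$, every point of $Z$ within distance $t'$ of $\Delta_x(t)$ lies in $\Delta_x(t+Ct')$.

\begin{lemma}\label{lem: area}
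For every $x\in Z\cap\overline\Omega_1$ we have $\int_{\Delta_x(1/4)}\beta\geq cA/N$.
\end{lemma}

\begin{proof}
On $\Delta_x(1)$ we have $V=g(\zeta)\partial_\zeta$ with $g$ holomorphic and $|g|\leq C$. Viewing $z_n$ as a function of $\zeta$, we get from \eqref{eq: transverse} that $|z_n'(0)|+|z_n''(0)|\geq c$. Hence $\int_{\Delta_x(1/4)}dd^c|z_n|^2\geq c$. By \eqref{eq: direction} and the continuity of $\beta$,
\[
N\beta\geq \frac An\,dd^c|z_n|^2-o(1)\,dd^c|z|^2\quad\text{on }B_p(2).
\]
The lemma follows by integration.
\end{proof}

\subsection{Balayage on the curve}
The hypothesis \eqref{eq: hyp} is used, through Lemma \ref{lem: area}, only in the next proposition.

\begin{proposition}\label{prop: sweep}
If $C_n$ is large enough, there exist $\delta\in(0,1/4)$ independent of $N$, an open subset $D$ of $Z\cap\Omega_0$, and $h\in C^0(\overline D)$ vanishing on $\partial D$, such that:
\begin{enumerate}
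\item $\alpha+dd^ch=0$ and $0\leq h\leq\eps$ on $D$;
\item $Z\cap\{b=a\}\subset D$, and $h\geq a$ on this set;
\item if $x\in D$ and $h(x)\geq a/4$, then $\Delta_x(\delta)\subset D$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1.} We spread out the measure $\beta|_Z$.

Take a maximal $c$-separated subset $\{x_j\}$ of $Z\cap\overline\Omega_0$, with $c$ so small that the discs $\Delta_{x_j}(1/4)$ cover this set. By comparing volumes in $X$, each point lies in at most $C_0=C_0(n)$ of the discs $\Delta_{x_j}(1)$.

Let $\mu_j$ be the restriction of $\beta$ to $\Delta_{x_j}(1/4)$, viewed as a measure in the variable $\zeta$. Let $\lambda$ be the normalized area measure of $\{|\zeta|<1/2\}$. Let $k\geq0$ be the radial function supported in $\{|\zeta|\leq1/2\}$ with $dd^ck=\lambda-\delta_0$. Then $k*\mu_j$ is continuous, is supported in $\overline{\Delta_{x_j}(3/4)}$, and is at most $C'/N$. We extend it by zero to $Z$ and put
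\[
\kappa=C_0^{-1}\sum_jk*\mu_j,\qquad\text{so that}\quad 0\leq\kappa\leq 1.
\]
Since $\sum\mu_j\leq C_0\beta$ on $Z$, we have $\beta+dd^c\kappa\geq C_0^{-1}\sum_j\lambda*\mu_j$.

On $\Delta_{x_j}(1/4)$ the measure $\lambda*\mu_j$ equals $\lambda$ times the total mass of $\mu_j$. On the same disc $\alpha\leq C\lambda/N$. Lemma \ref{lem: area} therefore gives $c_1=c_1(n)\in(0,1)$ such that $\beta+dd^c\kappa\geq c_1A\alpha$ near $Z\cap\overline\Omega_0$ in $Z$. We choose $C_n=3/c_1$. Then
\begin{equation}\label{eq: barrier}
dd^c(w+\kappa)\geq(c_1A-1)\alpha\geq\frac{2M}{\eps}\,\alpha\quad\text{on }Z\cap\Omega_0 .
\end{equation}

{\bf Step 2.} We define $h$ and prove (1) and (2).

Cover $Z\cap\partial\Omega_0$ by finitely many discs $\Delta_{y}(1/4)$ centered on this set. Let $D$ be the complement in $Z\cap\Omega_0$ of their closures. These discs do not meet the support of $b$. By \eqref{eq: barrier}, $D$ has no compact component. Each point of $\partial D$ lies on the boundary of a removed disc, so $D$ is regular for the Dirichlet problem. Let $h\geq0$ solve
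\[
dd^ch=-\alpha\ \text{ on }D,\qquad h=0\ \text{ on }\partial D .
\]
By \eqref{eq: barrier} the function $w+\kappa+2M\eps^{-1}h$ is subharmonic on $D$. It is thus at most $M+1\leq 2M$, which gives $h\leq\eps$. The function $b-h$ is subharmonic on $D$ and vanishes on $\partial D$. Hence $h\geq b$, which gives (2).

{\bf Step 3.} We prove (3).

Let $\Delta_y(1/4)$ be a removed disc, with coordinate $\zeta$. The function $h+CN^{-1}|\zeta|^2$ is subharmonic on $D\cap\Delta_y(3/4)$. Since $h\leq1$, the maximum principle gives
\[
h\leq\frac{\log(4|\zeta|)}{\log3}+\frac CN\quad\text{on }D\cap\Delta_y(3/4).
\]
Suppose that $x\in D$ and $\Delta_x(\delta)\not\subset D$. Then $\Delta_x(\delta)$ meets $\partial D$, so $x\in\Delta_y(1/4+C\delta)$ for one of the removed discs. Thus $h(x)\leq C\delta+C/N$. This is less than $a/4$ if $\delta$ is a small multiple of $a$.
\end{proof}

\subsection{Extension to a tube}
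The metric $|\cdot|e^{-h}$ on $L|_D$ is flat. We now extend it approximately, as a flat metric, to a neighborhood of the part of $D$ where $h$ is not too small. An arbitrarily thin neighborhood would not be enough, because we must cover the points of $K$ where $\sigma$ is less than a fixed multiple of $-\eps$.

Put $B=4n$ and $D_a=\{h\geq a/4\}$. Choose at most $C'N^n$ points $x_i\in D_a$ such that the discs $\Delta_{x_i}(\delta/8)$ cover $D_a$. Let $\zeta_i$ be the first coordinate on $Q_{x_i}$, and set
\[
U_i(t)=\{y\in Q_{x_i}: |\zeta_i(y)|<t\delta,\ \sigma(y)<-B\eps\},\qquad W=\bigcup_iU_i(1/4).
\]
For a point $y$ close to $Z$, let $\hat y$ be a nearest point of $Z$. On $U_i(1/2)$ we have $d_N(y,\hat y)\leq Ce^{-B\eps N}$. Conversely, the choice of the $x_i$ shows that
\begin{equation}\label{eq: in W}
\sigma(y)<-B\eps\ \text{ and }\ d_N(y,D_a)\leq c\delta\quad\Longrightarrow\quad y\in W .
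\end{equation}

Let $e_p$ be the frame attached to the chart $Q_{x_i}$. The function $h-\log|e_p|$ is harmonic and bounded by $2$ on $\Delta_{x_i}(\delta)$. It is the real part of a holomorphic function $g_i$ of $\zeta_i$. On $Q_{x_i}\cap\{|\zeta_i|<\delta\}$ we define a holomorphic frame of $L$ and its logarithmic norm by
\[
\tau_i=e^{g_i(\zeta_i)}e_p,\qquad H_i=\log|\tau_i| .
\]
Then $dd^cH_i=-\alpha$, and $H_i=h$ on $Z$. Moreover $H_i$ is $C'$-Lipschitz on $\{|\zeta_i|<3\delta/4\}$.

The quotient $q_{ij}=\tau_i/\tau_j$ has modulus one on $Z$, so it is locally constant on $Z$. Its logarithmic derivative is at most $C'$ where $|\zeta_i|,|\zeta_j|<3\delta/4$. For $y\in U_i(1/2)\cap U_j(1/2)$ we can therefore write
\begin{equation}\label{eq: cocycle}
q_{ij}(y)=\lambda_{ij}(y)\,e^{F_{ij}(y)},\qquad \lambda_{ij}(y):=q_{ij}(\hat y),\qquad |F_{ij}|\leq C'e^{-B\eps N}.
\end{equation}
The part of $Z$ within distance $c\delta$ of $\hat y$ lies in a disc on which $q_{ij}$ is constant. So $\lambda_{ij}$ is well defined and locally constant, and $F_{ij}$ is holomorphic. The points $\hat y$ stay in a compact subset of $\Delta_{x_i}(\delta)\cap\Delta_{x_j}(\delta)$, so $\lambda_{ij}$ takes finitely many values. The $\lambda_{ij}$ form a multiplicative cocycle of modulus one. The $F_{ij}$, being small, form an additive cocycle.

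Let $\theta_i$ be a cut-off function of $|\zeta_i|$, with values in $[0,1]$, equal to $1$ for $|\zeta_i|\leq\delta/4$ and to $0$ for $|\zeta_i|\geq\delta/3$. Following Richberg's gluing method, we define on $W$
\[
\rho(y)=\max\{-H_i(y)+N^{-2}\theta_i(y)\ :\ y\in U_i(1/2)\}.
\]
By \eqref{eq: cocycle} we have $|H_i-H_j|<N^{-2}$, so indices with $\theta_i(y)=0$ never realize the maximum. Also $dd^c\theta_i\geq-C'N\alpha$. It follows that $\rho$ is continuous and
\begin{equation}\label{eq: rho}
dd^c\rho\geq\alpha/2,\qquad \rho(y)=-h(\hat y)+o(1)\qquad\text{on }W .
\end{equation}
We consider the two tubes
\begin{align*}
T&=\{y\in W:\ \rho<-a/2,\ \ \sigma+2\rho<-(B+3)\eps\},\\
T'&=\{y\in W:\ \rho<-3a/5,\ \ \sigma<-(B+4)\eps\}.
\end{align*}

\begin{lemma}\label{lem: Cousin}
We have $T'\Subset T\Subset W$, and $T$ is Stein. Let $(G_{ij})$ be a holomorphic additive cocycle for the sets $U_i(1/2)$, with $|G_{ij}|\leq\nu$. Then there are holomorphic functions $G_i$ on $T\cap U_i(1/2)$ such that $G_{ij}=G_j-G_i$ and
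\[
|G_i|\leq C'N^Ce^{4(n-1)\eps N}\nu\quad\text{on }T'\cap U_i(1/4).
\]
\end{lemma}

\begin{proof}
By \eqref{eq: rho} we have $\rho\geq-\eps-o(1)$. So every $y\in T$ satisfies $\sigma(y)\leq-(B+1/2)\eps$ and $\hat y\in D_a$. By \eqref{eq: in W} this gives $\overline T\subset W$. The inclusion $\overline{T'}\subset T$ now follows from the definitions. The function
\[
\Psi=\max\big(\rho+a/2,\ \sigma+2\rho+(B+3)\eps\big)
\]
is continuous and psh on $W$, and $T=\{\Psi<0\}$. Hence $\rho-\log(-\Psi)$ is a continuous strictly psh exhaustion of $T$. By the theorems of Richberg and Grauert (see \cite{Dem}), $T$ is Stein.

Let $\xi_k=\theta_k/\sum_j\theta_j$, which is a partition of unity on $W$, and put $\tilde G_i=\sum_k\xi_kG_{ki}$. Then $G_{ij}=\tilde G_j-\tilde G_i$. The forms $\bar\partial\tilde G_i$ glue to a $\bar\partial$-closed form $\gamma$ on $W$ with $|\gamma|_\alpha\leq C'N^C\nu$. The volume of $W$ is at most $C'N^Ce^{-2(n-1)B\eps N}$.

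We apply Theorem \ref{thm: L2} on $T$ to the trivial bundle with weight $e^{-C'\rho}$. By \eqref{eq: rho}, the curvature condition holds for a constant $C'$ depending only on ${\rm Ric}(\alpha)$, and the weight is bounded above and below independently of $N$. We obtain $v$ with $\bar\partial v=\gamma$ on $T$ such that the holomorphic functions $G_i=\tilde G_i-v$ satisfy
\begin{equation}\label{eq: L2 Cousin}
\|G_i\|_{L^2(T\cap U_i(1/2))}\leq C'N^Ce^{-(n-1)B\eps N}\nu .
\end{equation}

Let $y\in T'\cap U_i(1/4)$. In the chart $Q_{x_i}$ consider the product of balls
\[
\Pi=\{|\zeta_i-\zeta_i(y)|<1/N,\ \ |f-f(y)|<e^{-(B+4)\eps N}\}.
\]
For $y'\in\Pi$ we have $\sigma(y')\leq-(B+4)\eps+o(1)$ and $h(\hat y')\geq3a/5-o(1)$. By \eqref{eq: in W} and \eqref{eq: rho}, $\Pi\subset T\cap U_i(1/2)$. The volume of $\Pi$ is at least $N^{-C}e^{-2(n-1)(B+4)\eps N}$. The mean value inequality on $\Pi$ and \eqref{eq: L2 Cousin} give the estimate.
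\end{proof}

\begin{proposition}\label{prop: frame}
There is a smooth function $H$ on $T$ with
\[
\alpha+dd^cH=0\ \text{ on }T,\qquad H=-\rho+o(1)\ \text{ on }\overline{T'} .
\]
For fixed large $N$, there are infinitely many multiples $m$ of $N$ and sections $\tau^{(m)}\in H^0(T,L^m)$ such that $\frac12e^{mH}\leq|\tau^{(m)}|\leq2e^{mH}$ on $T'$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem: Cousin} to the cocycle $F_{ij}$ of \eqref{eq: cocycle}. Since $B=4n$, we get $F_{ij}=F_j-F_i$ with
\[
|F_i|\leq C'N^Ce^{-4\eps N}=o(1)\quad\text{on }T'\cap U_i(1/4).
\]
The frames $\tau_i'=e^{F_i}\tau_i$ satisfy $\tau_i'=\lambda_{ij}\tau_j'$. Hence $H:=\log|\tau_i'|$ is well defined on $T$, and it has the required properties.

Now fix $N$. The functions $\lambda_{ij}$ take finitely many values, all of modulus one. By Dirichlet's approximation theorem there is a sequence of multiples $m\to+\infty$ of $N$ along which $\lambda_{ij}^m\to1$ uniformly. Along this sequence $\lambda_{ij}^m=e^{G_{ij}}$, where the $G_{ij}$ are locally constant and tend to $0$. For $m$ large they form an additive cocycle. Lemma \ref{lem: Cousin} gives $G_{ij}=G_j-G_i$ with $G_i\to0$ uniformly on $T'\cap U_i(1/4)$. The sections $e^{G_i}(\tau_i')^m$ agree on overlaps, and they define $\tau^{(m)}$.
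\end{proof}

\subsection{The last section}
All the results of the introduction will be deduced from the following statement.

\begin{theorem}\label{thm: key}
Assume \eqref{eq: hyp}. For infinitely many $m$ there is $s\in H^0(X',L^m)^n$ such that
\[
\frac1m\log|s|<(4n+8)\eps\ \text{ on }K',\qquad \frac1m\log|s|>-(4n+8)\eps\ \text{ on }K .
\]
\end{theorem}

\begin{proof}
{\bf Step 1.} We construct a global weight.

The function $\psi_0=\max(4a/5,\ \sigma+(B+6)\eps)$ is continuous and $\alpha$-psh on $X'$. We claim that
\begin{equation}\label{eq: boundary}
H<\psi_0-a/10\quad\text{on }\partial T' .
\end{equation}
At a point of $\partial T'$ we have $\rho=-3a/5$ or $\sigma=-(B+4)\eps$. In the first case $H=3a/5+o(1)$ and $\psi_0\geq4a/5$. In the second case $H\leq\eps+o(1)$ and $\psi_0\geq2\eps$. Since $a<\eps$, the claim follows.

Put $\psi=\max(\psi_0,H)$ on $T'$ and $\psi=\psi_0$ elsewhere. By \eqref{eq: boundary}, $\psi$ is continuous and $\alpha$-psh on $X'$. It satisfies $\psi\leq(B+7)\eps$ on $K'$. Again by \eqref{eq: boundary}, there is $\chi\in C_c^\infty(T')$, with values in $[0,1]$, equal to $1$ near $T'\cap\{H\geq\psi_0-a/10\}$. Thus
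\begin{equation}\label{eq: gap}
H\leq\psi-a/10\quad\text{on the support of }\bar\partial\chi .
\end{equation}

Let $K_0=K\cap\{\sigma\leq-(B+7)\eps\}$. If $y\in K_0$, then $d_N(y,\hat y)=o(1)$ and $b(\hat y)=a$. So $h(\hat y)\geq a$ by Proposition \ref{prop: sweep}. By \eqref{eq: in W} and \eqref{eq: rho} we get $y\in T'$ and $H(y)\geq a-o(1)>4a/5=\psi_0(y)$. Hence
\begin{equation}\label{eq: K0}
\chi=1\quad\text{and}\quad\psi=H>0\qquad\text{near }K_0 .
\end{equation}

{\bf Step 2.} We fix $N$ and let $m\to+\infty$ along the sequence of Proposition \ref{prop: frame}. The symbols $O$ and $o$ now refer to this limit.

Choose $m_1$ such that $m_1\alpha+{\rm Ric}(\alpha)\geq\alpha$ on $X'$. The metric $|\cdot|e^{-(m-m_1)\psi}$ on $L^m$ has curvature at least $m_1\alpha$. By Theorem \ref{thm: L2} and \eqref{eq: gap}, there is $v$ such that $\bar\partial v=\bar\partial\chi\cdot\tau^{(m)}$ and
\[
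\int_{X'}|v|^2e^{-2(m-m_1)\psi}\alpha^n=O(e^{-ma/5}).
\]
The section $t=\chi\tau^{(m)}-v$ is holomorphic on $X'$. Since $H\leq\psi$ on $T'$, its weighted $L^2$ norm is $O(1)$. The section $v$ is holomorphic near $K_0$. As $\psi$ is continuous, the mean value inequality on small balls gives
\[
|t|\leq e^{m(\psi+o(1))}\ \text{ on }K',\qquad |v|\leq e^{m(\psi-a/10+o(1))}\ \text{ on }K_0 .
\]
With \eqref{eq: K0} we obtain $|t|\geq\frac14e^{mH}\geq\frac14$ on $K_0$ for $m$ large. Finally we put
\[
s=\big((s_1')^{m/N},\dots,(s_{n-1}')^{m/N},\,t\big).
\]
On $K'$ we have $\sigma\leq\psi\leq(B+7)\eps$, which gives the upper bound. On $K_0$ the lower bound comes from $t$. On $K\setminus K_0$ we have $\sigma>-(B+7)\eps$, so
\[
\frac1m\log|s|\geq\sigma-\frac{\log n}{2N}>-(B+8)\eps .\qedhere
\]
\end{proof}

\section{Approximation and lemniscates}\label{sect: applications}

We return to the setting of Theorem \ref{thm: main}. To verify \eqref{eq: hyp} we use a penalized Monge-Amp\`ere equation, following an idea of R. Berman \cite{Ber}.

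\begin{lemma}\label{lem: approx}
Let $u\in\PSH(X,\omega)$ be continuous, let $K$ be a compact set disjoint from the support $S$ of $\omega_u^n$, and let $\eta>0$. For infinitely many $m$ there is $s\in H^0(X,L^m)^n$, with simple zeros, such that
\[
\frac1m\log|s|<u+\eta\ \text{ on }X,\qquad\frac1m\log|s|>u-\eta\ \text{ on }K .
\]
\end{lemma}

\begin{proof}
Fix $0<\delta<\min(1/6,\eta/3)$. Take a smooth strictly $\omega$-psh function $f$ with $|f-u|<\delta$. Take a smooth function $\chi\geq0$ which vanishes on $S$ and equals $1$ on a neighborhood $\Omega$ of $K$. By the Aubin-Yau theorem \cite{Yau}, for each $j\geq1$ there is a K\"ahler potential $\varphi$ with
\[
\omega_\varphi^n=e^{j(\varphi-f-\chi)}\omega_f^n .
\]
At a minimum point of $\varphi-f$ the exponent is non-negative. Hence $\varphi\geq f$ on $X$. At a maximum point of $\varphi-f-\chi$ we have $\omega_\varphi\leq\omega_f+dd^c\chi$. Hence $\varphi\leq f+\chi+O(1/j)$ on $X$.

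For $j$ large this gives $\varphi\leq u+2\delta$ on $S$, and so on $X$ by the domination principle. Thus $|\varphi-u|\leq2\delta$ and $\varphi-f\leq1/2$. It follows that $\omega_\varphi^n\leq e^{-j/2}\omega_f^n$ on $\Omega$. Therefore
\[
\tr_{\omega_\varphi}\omega\geq n\,(\omega^n/\omega_\varphi^n)^{1/n}\longrightarrow+\infty
\]
uniformly on $\Omega$ as $j\to+\infty$.

Give $L$ the metric $|\cdot|e^{-\varphi}$, whose curvature is $\alpha=\omega_\varphi$. Put $w=\sup_X\varphi-\varphi$, so that $\alpha+dd^cw=\omega$. For $j$ large, \eqref{eq: hyp} holds with $M={\rm osc}_Xu+1$ and $\eps=\delta/(4n+8)$. Theorem \ref{thm: key} gives the two inequalities. They persist under small perturbations of $s$. Since $L^m$ is very ample for $m$ large, Bertini's theorem lets us make the zeros simple.
\end{proof}

\subsection*{Proof of Theorem \ref{thm: main}}
Lemma \ref{lem: approx} gives (1) and (2). To obtain (3) at the same time, we first break the support into small pieces.

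Fix $r>0$ and let $O$ be the open $r$-neighborhood of $S$. Choose finitely many disjoint open sets $O_k\subset O$, of diameter less than $r$, whose union has full Lebesgue measure in $O$. Exhaust $\bigcup O_k$ by an increasing sequence $E_l$ of finite unions of closed coordinate balls. By Lemma \ref{lem: envelope} the functions $P_{E_l}(u)\geq u$ are continuous. Their decreasing limit equals $u$ almost everywhere on $O$, hence on $O$. By the domination principle it equals $u$ on $X$. By Dini's lemma we can fix $l$ such that $u'=P_{E_l}(u)$ satisfies $u\leq u'\leq u+r$.

Choose $\xi_k\in C_c^\infty(O_k)$ equal to $1$ near $E_l\cap O_k$. Apply Lemma \ref{lem: approx} to $u'$, with $K$ the complement of a neighborhood of $E_l$ on which $\sum\xi_k=1$. Let $v=m^{-1}\log|s|$ be the resulting function. Then $|v-u'|<\eta$ on the support of each $d\xi_k$. Integration by parts gives
\[
\int_X\xi_k(\omega_v^n-\omega_{u'}^n)=\sum_{i=0}^{n-1}\int_X(v-u')\,dd^c\xi_k\wedge\omega_v^i\wedge\omega_{u'}^{n-1-i}=O(\eta),
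\]
because the masses of the currents $\omega_v^i\wedge\omega_{u'}^{n-1-i}$ are fixed by cohomology. Both $\omega_v^n$ and $\omega_{u'}^n$ are carried by $\{\sum\xi_k=1\}$. So for $\eta<r$ small enough,
\[
\sum_k|\omega_v^n(O_k)-\omega_{u'}^n(O_k)|<r .
\]
Now take $r=1/(2j)$, $m\geq j$ and $u_j=v$. Then (1) and (2) hold, and $\omega_{u_j}^n-\omega_{u'}^n\to0$ weakly. We also have $\omega_{u'}^n\to\omega_u^n$ by \cite{BT82}. In view of \eqref{eq: zeros}, this proves (3). \qed

\subsection*{Proof of Theorem \ref{thm: Hilbert}}
We may assume that $U$ is bounded and open, and that $0\in K$. Since $K$ is polynomially convex, it lies in the interior of a finite union $E$ of closed balls whose polynomial hull $\widehat E$ is contained in $U$.

Let $\omega$ be the Fubini-Study form on $\PP^n$ and put $\ell=\frac12\log(1+|z|^2)$. The Siciak extremal function of $E$ is $V_E=\ell+P_E(-\ell)$. It is a continuous exhaustion of $\CC^n$ which vanishes exactly on $\widehat E$. Fix $\delta>0$ such that $U':=\{V_E<5\delta\}\Subset U$.

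We apply Lemmas \ref{lem: envelope} and \ref{lem: approx} to $P_E(-\ell)$ and the compact set $\PP^n\setminus U'$. For arbitrarily large $m$ we obtain a polynomial map $P:\CC^n\to\CC^n$ of degree $m$ such that
\[
\frac1m\log|P|<V_E+\delta\ \text{ on }\CC^n,\qquad\frac1m\log|P|>V_E-\delta\ \text{ on }\CC^n\setminus U' .
\]
The corresponding sections have no common zero at infinity, so $P$ is regular. The map $F=e^{-2\delta m}P$ satisfies
\[
|F|\leq e^{-\delta m}\ \text{ on }E,\qquad |F|\geq e^{2mV_E/5}\geq e^{2\delta m}\ \text{ on }\CC^n\setminus U' .
\]
For $m$ large this proves the first assertion.

The origin is interior to $E$, so $F(E)\subset E$ for $m$ large. Outside $U'$ the function $V_E$ dominates a positive multiple of $1+\log^+|z|$. Hence, for $m$ large, $F$ maps $\CC^n\setminus U'$ into itself, and $|F(z)|\geq|z|+1$ there. The set of points with bounded orbit therefore contains $E$ and is contained in $U'$. \qed

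\subsection*{Proof of Theorem \ref{thm: Stein}}
We have $(dd^c\log|F|)^n=0$ where $F\neq0$. The condition is thus sufficient, by the continuity of the Monge-Amp\`ere operator under uniform limits \cite{BT82}.

Conversely, assume that $(dd^cu)^n=0$. We may assume that $Y$ is connected and that $K$ is holomorphically convex. Take a smooth strictly psh exhaustion $\varrho$ of $Y$ such that $0$ is a regular value and $K$ lies in one connected component $X$ of $\{\varrho<0\}$. Fix $\delta\in(0,1)$ and a smooth function $f$ with $|f-u|<\delta$ on $\overline X$. For $t\in(0,1)$ consider the Dirichlet problem
\[
(dd^c\varphi)^n=t^n(dd^c\varrho)^n\ \text{ in }X,\qquad\varphi=f\ \text{ on }\partial X .
\]
The sum of $f$ and a large multiple of $\varrho$ is a smooth strictly psh subsolution. Hence there is a strictly psh solution $\varphi\in C^\infty(\overline X)$, by \cite{CKNS} in $\CC^n$ and by \cite{GL} on manifolds. The comparison principle gives
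\[
u+t\varrho-\delta\leq\varphi\leq u+\delta .
\]
Give the trivial bundle on $X$ the metric $e^{-\varphi}$, so that $\alpha=dd^c\varphi$. Put $w=\varrho-\varphi-\inf_X(\varrho-\varphi)$. Then $w$ is bounded independently of $t$, and
\[
\tr_\alpha(\alpha+dd^cw)=\tr_\alpha dd^c\varrho\geq n/t .
\]
For $t$ small, Theorem \ref{thm: key} gives $m$ and a holomorphic map $F$ from a neighborhood of $K$ to $\CC^n$ such that $|m^{-1}\log|F|-u|<3\delta$ on $K$. By the Oka-Weil theorem we may replace $F$ by a map holomorphic on $Y$. \qed

\subsection*{The Donaldson-Semmes equation}
Let $(X,L,\omega)$ be as in Theorem \ref{thm: main}. Let $\mathbb D$ be the unit disc and let $\pi:X\times\mathbb D\to X$ be the projection. Solutions of
\begin{equation}\label{eq: DS}
\pi^*\omega+dd^cu\geq0,\qquad(\pi^*\omega+dd^cu)^{n+1}=0
\end{equation}
need not be smooth, even for smooth K\"ahler boundary data \cite{RWN}. Smooth solutions are nevertheless dense.

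\begin{corollary}
Let $u$ be a continuous solution of \eqref{eq: DS} and let $r<1$. Then $u$ is a uniform limit on $X\times\{|\tau|\leq r\}$ of smooth solutions of the form
\[
\frac1{2m}\log\sum_{i=0}^n|s_i(x,\tau)|^2,
\]
where the $s_i$ are polynomials in $\tau$ with coefficients in $H^0(X,L^m)$.
\end{corollary}

The approximating forms are semipositive on the fibres $X\times\{\tau\}$, but they need not be K\"ahler there.

\begin{proof}
Take $r<r'<r''<1$ and a large integer $k$. The function $\max(u,k\log|\tau/r'|)$ equals $u$ near $\{|\tau|\leq r\}$ and equals $k\log|\tau/r'|$ near $\{|\tau|=r''\}$. Extend it by the latter expression for $|\tau|\geq r''$ and subtract $\frac k2\log(1+|\tau|^2)$. We obtain a continuous potential for $L\boxtimes\mathcal O(k)$ on $X\times\PP^1$. Its Monge-Amp\`ere measure vanishes near $X\times\{|\tau|\leq r\}$, so Theorem \ref{thm: main} applies.
\end{proof}

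\end{document}
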